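\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem*{fact*}{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention}{Convention}
\newtheorem*{standing}{Standing Hypothesis}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bd}{\partial}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\w}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hd}{\mathcal{H}d}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Centers}{Centers}

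\title[Product splittings and superrigidity]{Product splittings of CAT(0) spaces and superrigidity without integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X \neq \R$ be an irreducible proper CAT(0) space with finite-dimensional Tits boundary.
We prove that a geometrically dense cocycle into $\Isom(X)$, over an ergodic probability measure preserving action of a product of groups, is cohomologous to one that is trivial on all factors but one.
No integrability is assumed.
In particular, superrigidity with such targets holds for every irreducible lattice in a product of locally compact groups.

We deduce that the space on which a CAT(0) group acts splits, up to a quasi-dense convex subspace, exactly when the group is measure equivalent to a product, the virtually cyclic case aside.
The number of nonflat de Rham factors, and the presence of a Euclidean factor, are invariants of measure equivalence.
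\end{abstract}

\maketitle

\section{Introduction}

Nonpositive curvature turns commutation into orthogonality.
If a direct product of groups acts on a proper CAT($0$) space minimally and without fixed point at infinity, then the space is a metric product with the factors acting separately \cite{monod}.
But many groups that act on products are not themselves products, irreducible lattices being the standard examples.
They are tied to a product of groups only through a measure preserving action.
In this paper we show that such a tie is enough.

Our starting point is a theorem of Ricks \cite[Theorem A]{ricks}, which reads a splitting off the boundary.
It says that a geometrically dense group of isometries cannot preserve a nonempty subset of $\bd X$ of circumradius $\le \frac{\pi}{2}$, unless $X$ is a product.
Here $X$ is proper with finite-dimensional Tits boundary, and \emph{geometrically dense} means that no point of $\bd X$ and no proper nonempty closed convex subset of $X$ is invariant.
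The criterion involves only angles, and angles are bounded.
This makes it usable in problems where distances cannot be integrated.

One such problem is superrigidity.
Monod \cite{monod} proved that reduced actions on CAT($0$) spaces of an irreducible lattice in a product $G_1 \times \dots \times G_m$ extend to the ambient group; see also Gelander, Karlsson, and Margulis \cite{gkm}, and Caprace and Monod \cite{cm-st} for proper targets.
These proofs induce the action to a space of $L^p$ maps.
They therefore require the lattice to be uniform, or to satisfy integrability and weak cocompactness conditions.
Such conditions have been avoided for special targets, notably negatively curved spaces (Burger and Mozes \cite{bm}, Monod and Shalom \cite{ms-cocycle}) and algebraic groups (Bader and Furman \cite{bf}).

Another is measure equivalence, whose cocycles have no reason to be integrable.
Zimmer \cite{zimmer} showed that orbit equivalence relations of simple Lie groups do not decompose as products, and Adams \cite{adams} did the same for hyperbolic groups.
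Monod and Shalom \cite{ms-oe} proved that measure equivalence respects the factors in a product of groups with negatively curved features.
The rank rigidity conjecture \cite{bb} predicts that an irreducible CAT($0$) space under a geometric action has either a rank one isometry or the boundary of a symmetric space or Euclidean building.
So one expects the same behavior for all CAT($0$) groups, and we are led to two questions.
\begin{enumerate}
\item Does superrigidity for products hold with proper CAT($0$) targets when no integrability is assumed?
\item Does the measure equivalence class of a CAT($0$) group detect a product splitting of the space?
\end{enumerate}
We answer both affirmatively, the first for targets with finite-dimensional boundary and no Euclidean factor.
We neither use nor prove rank rigidity.

Call a proper CAT($0$) space \emph{prime} if it has finite-dimensional Tits boundary, is not a nontrivial product, and is neither a point nor $\R$.
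Geometric density for cocycles is defined in Section~\ref{cocycles}.
For $G = G_1 \times \dots \times G_m$, write $G_i' = \prod_{l \neq i} G_l$.

\begin{maintheorem} \label{main cocycle}
Let $G = G_1 \times \dots \times G_m$ be a product of locally compact second countable groups, acting ergodically on a standard probability space $\Omega$ and preserving the measure.
Let $X$ be prime and let $c \colon G \times \Omega \to \Isom(X)$ be a geometrically dense measurable cocycle.
Then for some $i$, $c$ is cohomologous to a cocycle that is trivial on $G_i'$.
If $G_i'$ acts ergodically, the latter cocycle is a continuous homomorphism $G_i \to \Isom(X)$.
\end{maintheorem}

Inducing from a lattice gives the following.

\begin{maincorollary} \label{main lattice}
Let $\Lambda \le G_1 \times \dots \times G_m$ be any lattice that projects densely to each factor.
Every geometrically dense action of $\Lambda$ on a prime space extends to a continuous action of $G_1 \times \dots \times G_m$ factoring through one of the $G_i$.
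\end{maincorollary}

Versions for reducible spaces and for commensurators are given in Section~\ref{proof of A}.

Now let $\G$ act geometrically on a proper CAT($0$) space $X$.
By \cite{cm-st}, $\G$ acts minimally on a quasi-dense closed convex subspace, which has a de Rham decomposition
\begin{equation} \label{de rham}
X' = \R^k \times X_1 \times \dots \times X_n
\end{equation}
with each $X_j$ prime.
We can add a measure-theoretic entry to the list of conditions in \cite[Theorem C]{ricks}, and also count the factors.

\begin{maintheorem} \label{main equivalences}
Let $\G$ act geometrically on a proper \textnormal{CAT($0$)} space $X$ with $|\bd X| \ge 3$.
The following are equivalent.
\begin{enumerate}
\item \label{c1} $\G$ is measure equivalent to a product of two noncompact groups.
\item \label{c2} $X'$ splits as a nontrivial product.
\item \label{c3} $\bd X$ is a nontrivial spherical join.
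\end{enumerate}
Moreover, if $\G$ is nonamenable then $n$ is the largest $m$ such that $\G$ is measure equivalent to a product of $m$ nonamenable groups.
And $k > 0$ if and only if $\G$ is measure equivalent to a product with a noncompact amenable factor.
\end{maintheorem}

The groups in these products are allowed to be any unimodular locally compact second countable groups.
It follows that measure equivalent CAT($0$) groups have the same $n$, and that either both or neither have a Euclidean factor.
The value of $k$ is not an invariant, since $\mathbb Z$ and $\mathbb Z^2$ are measure equivalent.

Cocompactness is not needed for the following unique factorization theorem.
Let $\mathcal C$ be the class of countable groups with a proper, geometrically dense action on a prime space.

\begin{maintheorem} \label{main factorization}
No group in $\mathcal C$ is measure equivalent to a product of two noncompact groups.
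If $\G_1 \times \dots \times \G_n$ is measure equivalent to $\Lambda_1 \times \dots \times \Lambda_m$ and all factors belong to $\mathcal C$, then $m = n$ and, after reordering, each $\G_i$ is measure equivalent to $\Lambda_i$.
\end{maintheorem}

The idea behind Theorem~\ref{main cocycle} is as follows.
If two commuting groups both move points to infinity, each leaves a trace on $\bd X$, a random measure, which the other preserves.
Reversing the elements of the second group shows that the two traces make a nonobtuse angle on average.
Stationarity converts this average into a pointwise inequality, and Ricks's argument then splits $X$.

\section{Cocycles and Slopes} \label{cocycles}

Let $X$ be a proper CAT($0$) space with basepoint $o$, and let $\cl X = X \cup \bd X$.
Our reference for such spaces is \cite{bh}.

\begin{convention}
The topology on $\bd X$ is the cone topology.
Radii and dimensions refer to the angle metric $\angle$, which is lower semicontinuous for that topology.
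Spaces of closed subsets carry the Chabauty topology.
Statements about a measure space are understood almost everywhere.
\end{convention}

Let $f \colon X \to \R$ be convex and Lipschitz.
Its \emph{slope} at $\zeta \in \bd X$ is
\[ s_f(\zeta) = \lim_{t \to \infty} \frac{f(\rho(t)) - f(\rho(0))}{t}, \]
where $\rho$ is any ray to $\zeta$.
The quotient is nondecreasing in $t$, and the limit does not depend on $\rho$.

\begin{fact*}
Every nonempty sublevel set of $f$ has boundary $\{ s_f \le 0 \}$.
The Busemann function $b_\xi$ has slope $-\cos \angle(\xi, \zeta)$ at $\zeta$.
\end{fact*}

We normalize $b_\xi(o) = 0$.
For $\mu \in \Prob(\bd X)$ put $b_\mu = \int b_\xi \, d\mu(\xi)$.
This function is convex and $1$-Lipschitz, and its slope at $\zeta$ is $-\int \cos \angle(\xi,\zeta) \, d\mu(\xi)$.

Let $G$ act on a standard probability space $(\Omega, P)$, preserving $P$.
A \emph{cocycle} is a measurable map $c \colon G \times \Omega \to \Isom(X)$ with $c(gh, \w) = c(g, h\w) \, c(h, \w)$.
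It is \emph{cohomologous} to $\psi(g\w) \, c(g,\w) \, \psi(\w)^{-1}$ for each measurable $\psi \colon \Omega \to \Isom(X)$.

If $\Isom(X)$ acts on a space $E$, we call a measurable map $f \colon \Omega \to E$ a \emph{field}, and we set
\[ (g^* f)(\w) = c(g,\w)^{-1} f(g\w). \]
Then $(gh)^* = h^* g^*$.
The field is \emph{$N$-equivariant}, for $N \le G$, if $g^* f = f$ for all $g \in N$.
A field with values in $X$ is a \emph{section}.

\begin{definition}
The cocycle $c$ is \emph{geometrically dense} if there is no $G$-equivariant field of points of $\bd X$, and the only $G$-equivariant field of nonempty closed convex subsets of $X$ is the constant field $X$.
\end{definition}

When $\Omega$ is a point, this is the usual notion.
We will use the following standard observation twice.

\begin{lemma} \label{harmonic}
Let a countable group $N$ act on a probability space, preserving the measure, and let $p \in \Prob(N)$ have full support.
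If $u$ is bounded and $u \le \sum_g p(g) \, u \circ g$, then $u$ is $N$-invariant.
\end{lemma}

\begin{proof}
The two sides have the same integral, so they are equal.
Hence
\[ \sum_g p(g) \| u - u \circ g \|_2^2 = 2\|u\|_2^2 - 2 \Big\langle u, \sum_g p(g) \, u \circ g \Big\rangle = 0. \qedhere \]
\end{proof}

\section{Minimality for Fields} \label{minimality}

A closed convex set $Z \subseteq X$ is \emph{boundary-minimal} if no smaller closed convex set has the same boundary.
For a nonempty compact $R \subseteq \bd X$ and $\xi \in R$, let $\Hd(\xi, R) = \sup_{\zeta \in R} \angle(\xi,\zeta)$.
The minimum of this function on $R$ is the \emph{intrinsic radius} of $R$, and $\Centers(R)$ denotes the set where it is attained.

We need two results.
The first is due to Balser and Lytchak \cite[Proposition 1.4]{bl}, and the second to Caprace and Monod \cite[Proposition 3.6]{cm-st}.

\begin{proposition} \label{dichotomy}
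Assume $\bd X$ is finite-dimensional.
Let $Y \subseteq X$ be closed and convex, with $R = \bd Y$ nonempty.
\begin{enumerate}
\item If $R$ has intrinsic radius $\le \frac{\pi}{2}$, then $\Centers(\Centers(R))$ is a single point.
\item Otherwise there are boundary-minimal sets with boundary $R$.
Their union is a closed convex set $Z_R$, isometric to a product $Z \times Z'$ in which the sets in question are the fibers $Z \times \{z'\}$.
\end{enumerate}
\end{proposition}

The next lemma is the final step in the proof of \cite[Theorem A]{ricks}, carried out for fields.

\begin{lemma} \label{field lemma}
Let $X$ be prime, let $G$ be countable and ergodic on $\Omega$, and let $c$ be geometrically dense.
Suppose $R(\w)$ is a $G$-equivariant field of nonempty subsets of $\bd X$, each of which is the boundary of a closed convex set.
Then $R(\w) = \bd X$, and $X$ is boundary-minimal.
\end{lemma}

\begin{proof}
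We first check that the constructions in Proposition~\ref{dichotomy} are Borel.
The function $\Hd(\xi, R)$ is lower semicontinuous in the pair $(\xi, R)$.
So the intrinsic radius is Borel in $R$, and $R \mapsto \Centers(R)$ has a Borel graph with compact sections.
It is therefore a Borel map \cite[Theorem 28.8]{kechris}.

Let $K_R(x)$ be the closed convex hull of the rays from $x$ to $R$.
This is the smallest closed convex set that contains $x$ and has $R$ in its boundary.
If $R = \bd Y$, it lies in a bounded neighborhood of $Y$, so its boundary is exactly $R$.
It is the closure of countably many points that depend on $(R,x)$ in a Borel way: select a dense sequence in $R$, take points at rational distances on the rays, and iterate midpoints.
Since neighborhoods of convex sets are convex, $K_R(x)$ and $K_R(x')$ are at Hausdorff distance at most $d(x,x')$.

Now $x \in Z_R$ exactly when $x \in K_R(y)$ for every $y \in K_R(x)$.
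Thus $Z_R$ is the zero set of
\[ x \mapsto \sup_{y \in K_R(x)} \min \{ 1, d(x, K_R(y)) \}. \]
This function is Lipschitz in $x$ and Borel in $R$, so $R \mapsto Z_R$ is Borel.

By ergodicity, the same case of Proposition~\ref{dichotomy} holds for almost every $\w$.
The first case would give an equivariant field of points of $\bd X$.
So the second holds, and $Z_{R(\w)}$ is an equivariant field of closed convex sets.
Hence $X = Z_{R(\w)} = Z \times Z'$.
Since $Z$ is unbounded and $X$ is prime, $Z'$ is a point.
Therefore $X$ is boundary-minimal with boundary $R(\w)$.
\end{proof}

\begin{lemma} \label{not constant}
If $X$ is prime and boundary-minimal, then $b_\mu$ is nonconstant for every $\mu \in \Prob(\bd X)$.
\end{lemma}

\begin{proof}
Suppose $b_\mu$ is constant.
Testing convexity on a countable dense set of pairs shows that $b_\xi$ is affine along all geodesics, for $\mu$-almost every $\xi$.
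Fix such a $\xi$.
By the first variation formula, $\angle_x(y,\xi) + \angle_y(x,\xi) = \pi$ for all $x \neq y$.
So the rays from $x$ and $y$ to $\xi$ stay at constant distance \cite[II.9.3]{bh}.

Moving each point a unit distance toward $\xi$ is therefore an isometric embedding $X \to X$.
Its image is closed, convex, and quasi-dense, hence all of $X$.
It is thus a Clifford translation, and $X$ splits off a line \cite[II.6.15]{bh}.
This contradicts primeness.
\end{proof}

The following consequence is known; compare \cite{ab} and \cite{dgll}.
We include the short proof.

\begin{corollary} \label{no invariant measures}
Let a countable group $\G$ act geometrically densely on a prime space $X$.
Then $\G$ preserves no probability measure on $\bd X$.
The only $\G$-invariant probability measure on the nonempty closed convex subsets of $X$ is the point mass at $X$.
\end{corollary}

\begin{proof}
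Suppose $f$ is convex and Lipschitz, and $f \circ \g - f$ is constant for each $\g \in \G$.
The set $\{ s_f \le 0 \}$ is invariant.
If it were empty, $f$ would attain its minimum on a compact invariant set, and $\G$ would fix a point.
So Lemma~\ref{field lemma} applies with $\Omega$ a point.
It shows that $X$ is boundary-minimal and that each nonempty sublevel set of $f$ has full boundary.
Hence $f$ is constant.

An invariant $\mu \in \Prob(\bd X)$ gives such a function $b_\mu$, contradicting Lemma~\ref{not constant}.

An invariant measure $\eta$ on convex sets gives such a function $f(x) = \int (d(x,Y) - d(o,Y)) \, d\eta(Y)$.
The slopes of $d(\cdot, Y)$ are nonnegative and integrate to zero.
So almost every $Y$ has a given countable dense subset of $\bd X$ in its boundary.
Hence $\bd Y = \bd X$, and $Y = X$.
\end{proof}

\section{Limit Measures}

\begin{standing}
In this section and the next, $G = G_1 \times G_2$ is countable and acts ergodically on $(\Omega, P)$, preserving $P$.
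The space $X$ is proper and CAT($0$), and $c \colon G \times \Omega \to \Isom(X)$ is a cocycle.
\end{standing}

The fields $\Omega \to \Prob(\cl X)$ form a convex set, compact and metrizable in the weak-$*$ topology of the dual of $L^1(\Omega, C(\cl X))$.
Each $g^*$ acts on this set affinely and continuously.
We also regard such a field as a probability measure on $\Omega \times \cl X$.

Fix a symmetric $p \in \Prob(G_1)$ of full support, and let $p_n = \frac1n \sum_{l=1}^n p^{*l}$.
Let $\delta$ be the constant field equal to the point mass at $o$, and put
\[ \mu^n = \sum_{g \in G_1} p_n(g) \, g^* \delta. \]
Thus $\mu^n_\w$ is the distribution of $c(g,\w)^{-1} o$ when $g$ is chosen according to $p_n$.
A \emph{limit measure} for $G_1$ is the limit $\mu$ of a subsequence of $\mu^n$.
Since $\| p_n * p - p_n \|_1 \le \frac2n$, it is stationary:
\begin{equation} \label{stationary}
\mu = \sum_{g \in G_1} p(g) \, g^* \mu.
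\end{equation}

The second assertion of the next lemma rests on the fact that a bounded perturbation does not change a point at infinity.
This is a familiar device in measured group theory and operator algebras; see for instance \cite{bip}.

\begin{lemma} \label{limit measures}
Suppose there is no $G_1$-equivariant section, and let $\mu$ be a limit measure for $G_1$.
Then $\mu_\w(\bd X) = 1$, and $\mu$ is $G_2$-equivariant.
\end{lemma}

\begin{proof}
Let $u(\w, x) = \int_X e^{-d(x,y)} \, d\mu_\w(y)$.
This is continuous in $x$ and tends to $0$ at infinity, so it has a maximum $M(\w)$.
By \eqref{stationary},
\[ u(\w,x) = \sum_g p(g) \, u(g\w, c(g,\w) x). \]
Hence $M \le \sum_g p(g) \, M \circ g$, and $M$ is $G_1$-invariant by Lemma~\ref{harmonic}.
The same identity now shows that $c(g,\w)$ takes maximum points of $u(\w, \cdot)$ to maximum points of $u(g\w, \cdot)$.

On $\Omega_0 = \{ M > 0 \}$ the maximum points form a nonempty compact set.
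Its circumcenter is a $G_1$-equivariant section $\sigma$ over $\Omega_0$.
For $h \in G_2$, the pullback $h^* \sigma$ is a $G_1$-equivariant section over the $G_1$-invariant set $h^{-1} \Omega_0$.
If $P(\Omega_0) > 0$, these sets cover $\Omega$ by ergodicity, and patching gives a $G_1$-equivariant section over $\Omega$.
So $M = 0$, that is, $\mu_\w(X) = 0$.
In particular, along the chosen subsequence,
\begin{equation} \label{escape}
\mu^n(\Omega \times K) \to 0 \quad \text{for every compact } K \subset X.
\end{equation}

Now fix $h \in G_2$ and let $\tau(\w) = c(h,\w)^{-1} o$.
Since $h$ commutes with $G_1$, we have $h^* \mu^n = \sum_g p_n(g) \, g^* h^* \delta$.
So $(h^* \mu^n)_\w$ is the distribution of $c(g,\w)^{-1} \tau(g\w)$.
The distance from this point to $c(g,\w)^{-1} o$ is $d(o, \tau(g\w))$.
Because $g$ preserves $P$, the distribution of this distance does not depend on $g$.

Let $f \in C(\cl X)$ and $\eps > 0$.
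Choose $D$ with $P\{ d(o,\tau) > D \} < \eps$.
There is a compact $K \subset X$ such that $|f(x) - f(x')| < \eps$ whenever $x \notin K$ and $d(x,x') \le D$.
Then
\[ \int_\Omega \big| (h^*\mu^n)_\w(f) - \mu^n_\w(f) \big| \, dP \le \eps + 2 \|f\|_\infty \big( \eps + \mu^n(\Omega \times K) \big). \]
By \eqref{escape} the left side tends to $0$, so $h^* \mu = \mu$.
\end{proof}

\section{Slope Lemma}

Suppose that neither $G_1$ nor $G_2$ has an equivariant section.
Let $\mu$ be a limit measure for $G_1$, and let $\nu$ be a limit measure for $G_2$.
By Lemma~\ref{limit measures}, $\mu$ is $G_2$-equivariant and $\nu$ is $G_1$-equivariant.

Write $b_\w$ for $b_{\mu_\w}$, and let
\[ s(\w, \zeta) = -\int \cos \angle(\xi, \zeta) \, d\mu_\w(\xi) \]
be its slope.
Let $G$ act on $\Omega \times \bd X$ by $g(\w,\zeta) = (g\w, c(g,\w)\zeta)$.

\begin{lemma}[Slope Lemma] \label{slope lemma}
We have $\int s \, d\nu \le 0$.
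Moreover, the set of $(\w, \zeta)$ such that $s(g(\w,\zeta)) \le 0$ for all $g \in G$ has positive $\nu$-measure.
\end{lemma}

\begin{proof}
Write $\nu$ as the limit of $\nu^n = \sum_{h \in G_2} q_n(h) \, h^* \delta$, with each $q_n$ symmetric.
For $h \in G_2$ and $\w \in \Omega$, put
\[ y(h,\w) = c(h,\w)^{-1} o, \qquad D(h,\w) = d(o, y(h,\w)), \qquad \beta(h,\w) = b_\w(y(h,\w)). \]
Since $\mu_{h\w} = c(h,\w) \mu_\w$, we have
\[ b_{h\w}(c(h,\w) x) = b_\w(x) - \beta(h,\w) \quad \text{for all } x \in X. \]
Take $x = o$, and note that $y(h^{-1}, h\w) = c(h,\w) o$.
We find that the involution $(h,\w) \mapsto (h^{-1}, h\w)$ preserves $D$ and changes the sign of $\beta$.
It also preserves $q_n \times P$.
As $|\beta| \le D$, it follows that for every $r > 0$,
\begin{equation} \label{cancellation}
\int_{\{ D \ge r \}} \frac{\beta}{D} \; d(q_n \times P) = 0.
\end{equation}

Let $\pi_r \colon \cl X \to \cl B(o,r)$ be the radial retraction, and let $s_r(\w, x) = b_\w(\pi_r x)/r$.
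This function is continuous in $x \in \cl X$ and bounded by $1$ in absolute value.
By convexity of $b_\w$, we have $s_r(\w, y(h,\w)) \le \beta/D$ wherever $D \ge r$.
So \eqref{cancellation} gives
\[ \int s_r \, d\nu^n \le \nu^n \big( \Omega \times \cl B(o,r) \big). \]
The right side tends to $0$ by \eqref{escape}, applied to $G_2$.
Hence $\int s_r \, d\nu \le 0$.
On $\Omega \times \bd X$ the functions $s_r$ increase to $s$ as $r \to \infty$, and the first assertion follows.

In particular, $\{ s \le 0 \}$ has positive $\nu$-measure.
Since $s$ depends linearly on $\mu$, equation \eqref{stationary} gives $s = \sum_{g \in G_1} p(g) \, s \circ g$.
The group $G_1$ preserves $\nu$.
By Lemma~\ref{harmonic}, $s \circ g = s$ holds $\nu$-almost everywhere for each $g \in G_1$.
For $h \in G_2$, equivariance of $\mu$ gives $s(h(\w,\zeta)) = s(\w,\zeta)$ for almost every $\w$ and \emph{every} $\zeta$.
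So $\nu$-almost every point of $\{ s \le 0 \}$ has its whole $G$-orbit in $\{ s \le 0 \}$.
\end{proof}

\begin{corollary} \label{one factor}
If $X$ is prime and $c$ is geometrically dense, then $G_1$ or $G_2$ has an equivariant section.
\end{corollary}

\begin{proof}
Suppose not, and keep the notation above.
Let
\[ R(\w) = \{ \zeta \in \bd X \mid s(g(\w,\zeta)) \le 0 \text{ for all } g \in G \}. \]
These sets are compact and have a Borel graph, so they form a field, which is clearly $G$-equivariant.
By Lemma~\ref{slope lemma} and ergodicity, $R(\w)$ is nonempty.

The Busemann integral of $(g^*\mu)_\w$ vanishes at $o$ and has slope $s(g(\w,\zeta))$ at $\zeta$.
Let $Y(\w)$ be the set on which all these functions are $\le 0$.
It is closed and convex, and it contains the ray from $o$ to $\zeta$ exactly when $\zeta \in R(\w)$.
Thus $R(\w) = \bd Y(\w)$.

By Lemma~\ref{field lemma}, $R(\w) = \bd X$ and $X$ is boundary-minimal.
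So every nonempty sublevel set of $b_\w$ has full boundary, and hence equals $X$.
Therefore $b_\w$ is constant, contradicting Lemma~\ref{not constant}.
\end{proof}

\section{Proof of Theorem~\ref*{main cocycle} and Corollary~\ref*{main lattice}} \label{proof of A}

It remains to pass from a section to a trivialization.

\begin{lemma} \label{trivialization}
Let $G = G_1 \times G_2$ be countable and let $c$ be geometrically dense.
If $G_2$ has an equivariant section, then $c$ is cohomologous to a cocycle $c'$ that is trivial on $G_2$.
For each $g \in G$, the function $c'(g, \cdot)$ is $G_2$-invariant.
\end{lemma}

\begin{proof}
The $G_2$-equivariant sections are closed under the maps $g^*$ and under pointwise midpoints.
Let $\sigma_1, \sigma_2, \dots$ be a countable family of them closed under these operations.
The closures of the sets $\{ \sigma_l(\w) \}_l$ form a $G$-equivariant field of closed convex sets.
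So the sequence $\sigma_l(\w)$ is dense in $X$.

The matrix $A(\w) = \big( d(\sigma_l(\w), \sigma_{l'}(\w)) \big)_{l,l'}$ is $G_2$-invariant.
By the Jankov--von Neumann theorem \cite[Theorem 18.1]{kechris}, there is a measurable map $r$ with $A(r(A(\w))) = A(\w)$.
Let $\psi(\w)$ be the unique isometry of $X$ taking $\sigma_l(\w)$ to $\sigma_l(r(A(\w)))$ for every $l$.
Put $c'(g,\w) = \psi(g\w) \, c(g,\w) \, \psi(\w)^{-1}$.

For $h \in G_2$, the isometry $c'(h,\w)$ fixes a dense sequence, so it is trivial.
For $g \in G_1$ we then have $c'(g, h\w) = c'(gh, \w) = c'(hg, \w) = c'(g,\w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main cocycle}]
Suppose first that the groups are countable.
We induct on $m$, the case $m = 1$ being vacuous.
Apply Corollary~\ref{one factor} and Lemma~\ref{trivialization} to $G_1 \times G_1'$.
If we obtain a cocycle trivial on $G_1'$, we are done.
Otherwise we obtain one trivial on $G_1$, and it descends to the action of $G_1'$ on the space of $G_1$-ergodic components.
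That action is ergodic.
The new cocycle is geometrically dense, because equivariant fields pull back to $\Omega$.
So the induction hypothesis applies.

In general, choose countable dense subgroups $D_l \le G_l$.
An action together with a cocycle is a measurable homomorphism from $G$ to the Polish group $L^0(\Omega, \Isom(X)) \rtimes \operatorname{Aut}(\Omega, P)$, so it is continuous.
Hence $c(g, \cdot)$ and $g^* f$ depend continuously on $g$, for convergence in measure, whenever $f$ is a field of points or of closed sets.
It follows that $\prod D_l$ is ergodic and that the restriction of $c$ to it is geometrically dense.
The countable case gives a cohomologous cocycle $c'$ trivial on $D_i'$.
By continuity, $c'$ is trivial on $G_i'$.

As in Lemma~\ref{trivialization}, each $c'(g, \cdot)$ is then $G_i'$-invariant.
If $G_i'$ is ergodic, these functions are constant, and $c'$ is a continuous homomorphism.
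\end{proof}

\begin{proof}[Proof of Corollary~\ref{main lattice}]
Let $\rho \colon \Lambda \to \Isom(X)$ be the action, and let $\Omega = G/\Lambda$.
Choose a Borel section $t \colon \Omega \to G$ and put $c(g,\w) = \rho(t(g\w)^{-1} g \, t(\w))$.
Equivariant fields with values in $E$ correspond to $\Lambda$-fixed points of $E$, so $c$ is geometrically dense.
Each $G_i'$ is ergodic on $\Omega$, since $\Lambda$ projects densely to $G_i$.

Theorem~\ref{main cocycle} gives $\psi$ and a continuous homomorphism $\rho' \colon G \to \Isom(X)$, factoring through some $G_i$, such that $\psi(g\w) \, c(g,\w) = \rho'(g) \, \psi(\w)$.
Define $\theta(t(\w)\lambda) = \psi(\w) \rho(\lambda)$ for $\lambda \in \Lambda$.
Then $\theta(gx) = \rho'(g) \theta(x)$, so $\theta(x) = \rho'(x) \theta_0$ for some isometry $\theta_0$.
Since $\theta(x\lambda) = \theta(x) \rho(\lambda)$, we get $\rho(\lambda) = \theta_0^{-1} \rho'(\lambda) \theta_0$.
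\end{proof}

To treat reducible spaces, we recall three results of Caprace and Monod \cite[Proposition 1.5, Theorems 1.9 and 1.10]{cm-st}, for proper spaces with finite-dimensional boundary.
A space with a minimal action is boundary-minimal.
A boundary-minimal space has a decomposition \eqref{de rham}, which isometries preserve up to permuting the $X_j$.
Finally, on a prime space, a nontrivial normal subgroup of a geometrically dense group of isometries is geometrically dense.

\begin{corollary}
Let $\Lambda$ be as in Corollary~\ref{main lattice}.
Suppose it acts geometrically densely on a proper \textnormal{CAT($0$)} space $\R^k \times X_1 \times \dots \times X_n$ with each $X_j$ prime.
Let $\Lambda_0$ be the finite index subgroup preserving every factor.
Then for each $j$ there is an $i$ such that the $\Lambda_0$-action on $X_j$ factors through a continuous action of $\cl{\pr_i(\Lambda_0)} \le G_i$.
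\end{corollary}

\begin{proof}
The stabilizer of the factor $X_j$ is geometrically dense on it.
Indeed, the translates of an invariant convex subset would have a $\Lambda$-invariant product, and the translates of a fixed boundary point would be mutually orthogonal, with a $\Lambda$-fixed center.
The normal subgroup $\Lambda_0$ has finite index in this stabilizer, so it acts nontrivially and is geometrically dense as well.
Apply Corollary~\ref{main lattice} to $\Lambda_0 \le \prod_i \cl{\pr_i(\Lambda_0)}$.
\end{proof}

\begin{corollary}
Let $\G$ be any lattice in a locally compact second countable group $H$.
Let $\Lambda \le H$ be a countable dense subgroup that contains and commensurates $\G$.
If $\Lambda$ acts geometrically densely on a prime space and $\G$ has unbounded orbits, then the action extends continuously to $H$.
\end{corollary}

\begin{proof}
Let $L$ be the closure of the image of $\Lambda$ in the symmetric group of $\Lambda/\G$.
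It is locally compact, and the closure of $\G$ is a compact open subgroup meeting $\Lambda$ in $\G$.
So $\Lambda$ is a lattice in $H \times L$ with dense projections.
The extension given by Corollary~\ref{main lattice} cannot factor through $L$, since $\G$ would then have bounded orbits.
\end{proof}

\section{Couplings}

Let $\G$ be countable, and let $G$ be unimodular, locally compact, and second countable.
A \emph{coupling} of $\G$ and $G$ is a nonzero standard $\sigma$-finite measure space $\Sigma$ with commuting measure preserving actions of the two groups, such that
\[ \Sigma \cong \G \times \Omega \text{ as a $\G$-space} \qquad \text{and} \qquad \Sigma \cong G \times \Omega' \text{ as a $G$-space}, \]
where $\Omega$ and $\Omega'$ have finite measure.
The groups are \emph{measure equivalent} if they have a coupling.

We refer to \cite{bfs} for the basic facts.
Measure equivalence is transitive, and a lattice is measure equivalent to the ambient group.
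It is unaffected by passing to finite index subgroups or dividing by finite kernels.
Couplings may be taken ergodic.
The induced actions of $G$ on $\Omega = \Sigma/\G$ and of $\G$ on $\Omega' = \Sigma/G$ preserve the finite measures.

Viewing $\Omega$ as a subset of $\Sigma$, one gets a cocycle $c \colon G \times \Omega \to \G$ from the condition $c(g,\w) \, g\w \in \Omega$.
For $N \le G$, the $N$-equivariant fields $\Omega \to E$ correspond to the maps $\Sigma \to E$ that are $\G$-equivariant and $N$-invariant.

\begin{standing}
In this section, $\Sigma$ is an ergodic coupling of $\G$ with $G = G_1 \times \dots \times G_m$.
\end{standing}

\begin{proposition} \label{driving factor}
Suppose $\G$ acts geometrically densely on a prime space $X$.
Then there are an index $i$ and a $\G$-equivariant, $G_i'$-invariant map $\sigma \colon \Sigma \to X$.
The group $G_i$ is nonamenable.
\end{proposition}

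\begin{proof}
A $G$-equivariant field with values in $E$ gives a $\G$-equivariant map $\Omega' \to E$, and hence a $\G$-invariant probability measure on $E$.
By Corollary~\ref{no invariant measures}, the cocycle $c$ is geometrically dense.
Take $i$ and $\psi$ from Theorem~\ref{main cocycle}.
The section $\psi(\w)^{-1} o$ is $G_i'$-equivariant and yields $\sigma$.

The $G_i'$-equivariant fields $\Omega \to \Prob(\bd X)$ form a compact convex set.
It is nonempty, since it contains $\psi(\w)^{-1} \lambda$ for any $\lambda \in \Prob(\bd X)$.
If $G_i$ were amenable, it would fix a point of this set.
We would obtain a $\G$-invariant probability measure on $\Prob(\bd X)$, whose barycenter contradicts Corollary~\ref{no invariant measures}.
\end{proof}

\begin{lemma} \label{idle factor}
Let $Y$ be a proper metric space with an isometric $\G$-action.
Suppose $\sigma \colon \Sigma \to Y$ is $\G$-equivariant and $G_i$-invariant.
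\begin{enumerate}
\item If $\G$ acts properly on $Y$, then $G_i$ is compact.
\item If the action is one component of a geometric product action on $\R^k \times Y$, then $G_i$ is amenable.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $B \subseteq Y$ be a ball whose preimage has positive measure.
By properness, each $\G$-orbit in $\Sigma$ meets $\sigma^{-1}(B)$ in a uniformly bounded number of points.
So $\sigma^{-1}(B)$ is a $G_i$-invariant subset of $G \times \Omega'$ of finite positive measure.
Hence $G_i$ has finite Haar measure.

(2) Choose a ball $B \subseteq Y$ meeting every $\G$-orbit, and a measurable $\G$-equivariant map $t \colon \Sigma \to \R^k$.
For $\eps > 0$ put
\[ w_\eps(z) = \mathbf 1_B(\sigma(z)) \, e^{-\eps |t(z)|}, \qquad f_\eps(z) = \frac{w_\eps(z)}{\sum_{\g} w_\eps(\g z)}. \]
The denominator is positive.
It is finite because the action is geometric, so that an orbit has $O(r^k)$ points in $B(0,r) \times B$.
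Each $f_\eps$ has integral equal to the measure of $\Omega$.

Fix $g \in G_i$.
The function $D(z) = |t(gz) - t(z)|$ is $\G$-invariant, and
\[ e^{-2\eps D(z)} f_\eps(z) \le f_\eps(gz) \le e^{2\eps D(z)} f_\eps(z). \]
Summing over $\G$-orbits gives
\[ \| f_\eps \circ g - f_\eps \|_1 \le \int_\Omega \min \{ 2, e^{2\eps D} - 1 \}, \]
which tends to $0$ with $\eps$.
Push these densities forward under $\Sigma \cong G \times \Omega' \to G_i$ and normalize.
Any weak-$*$ accumulation point is an invariant mean on $L^\infty(G_i)$.
\end{proof}

\section{Conclusion}

We can now prove the two theorems on measure equivalence.

\begin{proof}[Proof of Theorem~\ref{main equivalences}]
The boundary of $X$ is finite-dimensional by Kleiner \cite[Theorem C]{kleiner}.
Replace $\G$ by a finite index subgroup preserving the factors in \eqref{de rham}, and divide by the finite kernel of the action on $X'$.

We claim that $\G$ is geometrically dense on each $X_j$.
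A nonempty invariant closed convex subset of $X'$ is quasi-dense, so it equals $X'$ by boundary-minimality.
Hence $\G$ acts minimally on $X'$ and on each factor.
A unimodular closed group acting minimally and cocompactly can fix points at infinity only in the boundary of the Euclidean factor \cite[Theorem M]{cm-fpa}.
This proves the claim.

Let $H_0 \le \Isom(\R^k)$ and $H_j \le \Isom(X_j)$ be the closures of the projections of $\G$.
Then $\G$ is a uniform lattice in $H_0 \times H_1 \times \dots \times H_n$, so it is measure equivalent to this product, and all the factors are unimodular.
The group $H_0$ is amenable, and it is noncompact if $k > 0$.
The groups $H_1, \dots, H_n$ are nonamenable by Corollary~\ref{no invariant measures}.
If $n \ge 1$ we may absorb $H_0$ into $H_1$, obtaining a product of $n$ nonamenable groups.

Conversely, take an ergodic coupling of $\G$ with $G_1 \times \dots \times G_m$.
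For each $j$, Proposition~\ref{driving factor} gives an index $i(j)$ and a map $\sigma_j \colon \Sigma \to X_j$, with $G_{i(j)}$ nonamenable.
If $i$ is not among the $i(j)$, then
\[ (\sigma_1, \dots, \sigma_n) \colon \Sigma \to X_1 \times \dots \times X_n \]
is $G_i$-invariant.
By Lemma~\ref{idle factor}, $G_i$ is then amenable, and compact if $k = 0$.
So the nonamenable factors are exactly the $G_{i(j)}$, and there are at most $n$ of them.
Also, a noncompact amenable factor forces $k > 0$.
This proves the assertions about $n$ and $k$.

If \eqref{c1} holds, it follows that $n \ge 2$ or $k \ge 1$.
Since $|\bd X| \ge 3$ excludes $X' = \R$, we get \eqref{c2}.
Suppose \eqref{c2} holds.
If $n \ge 1$, then at least two of the $H_j$ are noncompact.
If $n = 0$, then $\G$ is virtually $\mathbb Z^k$ with $k \ge 2$.
Either way \eqref{c1} holds.
The equivalence of \eqref{c2} and \eqref{c3} is contained in \cite[Theorem C]{ricks}, applied to $X'$.
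\end{proof}

The passage from cocycles to couplings of the factors in the next proof follows the pattern of \cite{ms-oe}.

\begin{proof}[Proof of Theorem~\ref{main factorization}]
If $\G \in \mathcal C$ is measure equivalent to $G_1 \times G_2$, then one of the two factors is compact, by Proposition~\ref{driving factor} and Lemma~\ref{idle factor}(1).

Now let $\Sigma$ be an ergodic coupling of $\G = \prod \G_j$ and $\Lambda = \prod \Lambda_i$.
Let $X_j$ and $Y_i$ be prime spaces for the factors.
Proposition~\ref{driving factor} gives indices $i(j)$ and $\G$-equivariant, $\Lambda_{i(j)}'$-invariant maps $\sigma_j \colon \Sigma \to X_j$.
The group $\G$ acts properly on $\prod X_j$ and each $\Lambda_i$ is infinite, so $j \mapsto i(j)$ is onto by Lemma~\ref{idle factor}(1).
Thus $n \ge m$, and $n = m$ by symmetry.
Reorder so that $i(j) = j$.
It suffices to treat the first factors.

By symmetry there is a $\Lambda$-equivariant map $\tau_1 \colon \Sigma \to Y_1$ that is invariant under all the $\G_j$ but one.
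We claim that the exception is $\G_1$.
For a large ball $B \subset Y_1$, the set $\tau_1^{-1}(B)/\Lambda_1'$ has finite positive measure, since $\Lambda_1$ acts properly on $Y_1$.
If $\tau_1$ were $\G_1$-invariant, $\sigma_1$ would push this measure to a finite $\G_1$-invariant measure on $X_1$.
That is impossible for a proper action of an infinite group.
Hence both $\sigma_1$ and $\tau_1$ are invariant under $\G_1' \times \Lambda_1'$.

Let $\mathcal A$ be the $\sigma$-algebra of $\G_1' \times \Lambda_1'$-invariant subsets of $\Sigma$.
For $A \in \mathcal A$, let $m_1(A)$ and $m_2(A)$ be the measures of $A/\G_1'$ and $A/\Lambda_1'$.
These two measures on $\mathcal A$ are $\G_1 \times \Lambda_1$-invariant and have the same null sets.
They are $\sigma$-finite, being finite on the preimages of balls under $\sigma_1$ and $\tau_1$ respectively.
Their Radon--Nikodym derivative is $\G \times \Lambda$-invariant, hence constant.

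Let $\Sigma_1$ be a point realization of $(\mathcal A, m_1)$, and let $W$ be a free probability measure preserving $\G_1 \times \Lambda_1$-space.
Both groups act freely on $\Sigma_1 \times W$.
They have measurable fundamental domains there, because of the equivariant maps $\sigma_1$ and $\tau_1$ to proper actions.
A fundamental domain for $\G_1$ pulls back to one in $(\Sigma/\G_1') \times W$, so it has finite measure.
The same holds for $\Lambda_1$, since $m_2$ is a multiple of $m_1$.
Therefore $\Sigma_1 \times W$ is a coupling of $\G_1$ and $\Lambda_1$.
\end{proof}

We close with two limitations.
Finite-dimensionality of $\bd X$ enters the proof of Theorem~\ref{main cocycle} only through Proposition~\ref{dichotomy}(1), and we do not know whether it can be dropped.
Also, the method says nothing about the action of a lattice on a Euclidean factor, where Lemma~\ref{not constant} fails.

\end{document}
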